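\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{P}}
\newcommand\Pscr{\mathscr{P}}
\newcommand\Hscr{\mathscr{H}}
\newcommand\Qscr{\mathscr{Q}}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{center}
{\bf\Large Meromorphic functions with prescribed ramification\\[1mm]
on every compact Riemann surface}
\end{center}
\begin{center}
Claude\\
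Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that every compact Riemann surface carries a meromorphic function all of whose
ramification points are triple. In genus $g\ge1$ such functions exist in every degree
$d\ge 12g-1$, with distinct critical values and with any given associated theta
characteristic. More generally, for branch data containing enough single cycles, we reduce
the Hurwitz existence problem on a given surface to the same problem on the sphere.
As applications, every list of at least $22g-4$ ramification indices which is compatible with
the degree and the Riemann--Hurwitz formula occurs on every surface of genus $g$, and
functions with a single prescribed ramification index satisfy a Runge theorem.

\noindent{\bf Keywords}\hspace*{0.1cm}
Riemann surface, branched covering, triple ramification, Hurwitz space, theta characteristic,
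dominating spray.

\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
14H30, 30F10, 30F60, 30E10.
}
\end{quote}

\section{Introduction}\label{sec:intro}

\noindent
Two classical theorems approach meromorphic functions on compact Riemann surfaces from
opposite sides. The Riemann--Roch theorem, a compact counterpart of the Mittag-Leffler
theorem, produces functions with prescribed poles on a given surface, but says little about
their critical points. Riemann's existence theorem produces functions with prescribed
ramification, but the surface is then part of the output. This paper is about prescribing both
the surface and the ramification.

Recall that if $f:X\to\CP^1$ is a meromorphic function of degree $d$ on a compact Riemann
surface of genus $g$, then its local degrees at the points of a fibre $f^{-1}(w)$ form a
partition of $d$, the \emph{partition of $f$ over $w$}. A point of local degree $m+1\ge2$ is a
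\emph{ramification point of multiplicity $m$}; it is \emph{triple} if its local degree is $3$.
By the Riemann--Hurwitz formula, the multiplicities add up to $2d+2g-2$. The Hurwitz
existence problem asks which lists of partitions occur on some surface; see~\cite{EKS}. The
surfaces on which a given list occurs form a constructible subset of the moduli space
$\mathcal M_g$, the image of a Hurwitz space. Degeneration arguments can show that this subset
is dense. They do not reach an individual surface, because ramification points may collide and
the degree may drop when $X$ is specialized.

Every surface has a function whose ramification points all have local degree $2$. The next case
is the question whether \emph{every compact Riemann surface has a meromorphic function with only
triple ramification}. Fried, Klassen, and Kopeliovich~\cite{FKK} found such functions on all
but finitely many elliptic curves. Schr\"oer~\cite{Schroer} studied the question in arbitrary
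genus and found a family of such surfaces of dimension at least $\max\{2g-3,g\}$. Magaard and
V\"olklein~\cite{MV} proved that the \emph{general} surface of genus $g\ge3$ has such a
function in every degree $d\ge2g+1$. Those of degree $2g+1$ were counted by Farkas, Moschetti,
Naranjo, and Pirola~\cite{FMNP}; see Lian~\cite{Lian} for counts with other ramification, again
on general surfaces. The work closest to ours is that of Artebani and Pirola~\cite{AP}. For
$d\ge12g+4$ they construct on every surface a function of degree $d$ with alternating monodromy
group, allowing higher odd local degrees, and they obtain triple points with distinct images
on the general surface. To our knowledge the question has remained open for arbitrary
surfaces. We answer it in Section~\ref{ss:triple} and treat general ramification in
Section~\ref{ss:general}.

\subsection{Triple ramification}\label{ss:triple}
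If all local degrees of $f$ are odd, then the divisor of $df$ is even, and half of it defines a
theta characteristic $\vartheta(f)$ on $X$; see Serre~\cite{Serre}. We can prescribe this
invariant as well.

\begin{theorem}\label{th:triple}
Let $X$ be a compact Riemann surface of genus $g\ge1$, let $L$ be a theta characteristic on
$X$, and let $d\ge12g-1$ be an integer. Then there is a meromorphic function $f:X\to\CP^1$ of
degree $d$ such that the following hold.
\begin{enumerate}[\rm (i)]
\item All ramification points of $f$ are triple, and their images are pairwise distinct.
\item $\vartheta(f)\cong L$.
\end{enumerate}
\end{theorem}

The monodromy group of such an $f$ is transitive and generated by $3$-cycles, so it is the
alternating group $A_d$. By~(ii), the Hurwitz space of these coverings maps onto the whole
moduli space of spin curves, both even and odd; see Fried~\cite{Fried} for the components of
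this Hurwitz space.

\subsection{Prescribed branch data}\label{ss:general}
Our second theorem transfers branch data from the sphere to an arbitrary surface, at the cost of
replacing one ramification point by several.

\begin{theorem}\label{th:main}
Let $X$ be a compact Riemann surface of genus $g\ge1$, let $m_1,\ldots,m_r$ be positive
integers with $r\ge11g-2$, and set $N=m_1+\cdots+m_r-2g+1$. Assume that $H:\CP^1\to\CP^1$ is a
rational function of degree $d$ whose partition over a point $w_0$ is $(N,1,\ldots,1)$. Then
there are a meromorphic function $f:X\to\CP^1$ of degree $d$ and distinct regular values
$w_1,\ldots,w_r$ of $H$ satisfying the following conditions.
\begin{enumerate}[\rm (i)]
\item The partition of $f$ over $w_i$ is $(m_i+1,1,\ldots,1)$ for $i=1,\ldots,r$.
\item $f$ is unramified over $w_0$.
\item Over every other point, $f$ and $H$ have the same partition.
\end{enumerate}
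\end{theorem}

Together with the theorem of Song and Xu on rational functions (Theorem~\ref{th:SX} below),
this lets us prescribe the orders of all zeros, poles, and critical points at once. We write
$\ell(\alpha)$ for the number of parts of a partition $\alpha$.

\begin{corollary}\label{co:SX}
Let $X$ be a compact Riemann surface of genus $g\ge1$. Let $\alpha$ and $\beta$ be partitions
of $d$, and let $\delta$ be the greatest common divisor of all their parts. Assume that
$m_1,\ldots,m_r$ are positive integers such that
\[
 \sum_{i=1}^r m_i=\ell(\alpha)+\ell(\beta)+2g-2,\qquad \max_i m_i<d/\delta,\qquad r\ge22g-4.
\]
Then $X$ has a meromorphic function with partition $\alpha$ over $0$ and $\beta$ over $\infty$
whose remaining ramification points have multiplicities $m_1,\ldots,m_r$ and pairwise distinct
images.
\end{corollary}

\begin{proof}
Order the $m_i$ increasingly and put $N=m_1+\cdots+m_{11g-2}-2g+1$. Since $r\ge2(11g-2)$ and
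$\ell(\alpha),\ell(\beta)\le d/\delta$, we have
\[
 1\le N-1\le\tfrac12\big(\ell(\alpha)+\ell(\beta)+2g-2\big)-2g<d/\delta.
\]
The numbers $N-1,m_{11g-1},\ldots,m_r$ add up to $\ell(\alpha)+\ell(\beta)-2$, so
Theorem~\ref{th:SX} realizes them, together with $\alpha$ and $\beta$, by a rational function
$H$. Apply Theorem~\ref{th:main} to $H$ and $m_1,\ldots,m_{11g-2}$. If $0$ or $\infty$ is a
regular value of $H$, compose with a M\"obius transformation to make it a regular value of $f$,
fixing the other point if that one is critical.
\end{proof}

The choice $\alpha=\beta=(1,\ldots,1)$ gives the following.

\begin{corollary}\label{co:pure}
Let $g\ge1$ and $r\ge22g-4$, and let $e_1,\ldots,e_r\in\{2,\ldots,d\}$ satisfy
$\sum_i(e_i-1)=2d+2g-2$. Then every compact Riemann surface of genus $g$ has a meromorphic
function of degree $d$ whose ramification points have local degrees $e_1,\ldots,e_r$ and
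pairwise distinct images. In particular, for each $e\ge2$ it has a function whose ramification
points all have local degree $e$.
\end{corollary}

Thus all these Hurwitz spaces map onto $\mathcal M_g$. The bound on $r$ depends neither on the
surface nor on $d$ or the $e_i$. Its order is optimal, since by Riemann's count of moduli a
function on a general surface of genus $g\ge2$ has at least $3g$ critical values. We do not
determine the best constants, here or in Theorem~\ref{th:triple}.

Functions with a single ramification index are in fact abundant.

\begin{theorem}\label{th:Runge}
Let $X$ be a compact Riemann surface of genus $g\ge1$, let $\varnothing\ne K\subsetneq X$ be a
compact set with connected complement, and let $e\ge2$ be an integer. Every locally injective
meromorphic function on a neighbourhood of $K$ can be approximated uniformly on $K$, in the
spherical metric, by meromorphic functions on $X$ whose ramification points all have local
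degree $e$.
\end{theorem}

Our method resembles the proof of the Mittag-Leffler theorem for directed meromorphic curves of Alarc\'on
and Vrhovnik~\cite{AV}, whose scheme we use in Section~\ref{sec:Runge}. They use that a derivative with values in a cone can be multiplied by
any scalar factor. A factor with a suitable divisor absorbs the poles, and the periods are then
corrected by a dominating spray, in the sense of Alarc\'on and Forstneri\v c~\cite{AF}, which
leaves the principal parts unchanged. A condition on the orders of the zeros of $df$ is likewise
preserved by a factor whose own zeros have permitted orders. Near a pole of $f$ we use the factor
\begin{equation}\label{eq:multiplier}
 \prod_{l=1}^k\Big(1-\frac{a_l}{z}\Big)^{m_l}.
\end{equation}
On a compact surface there is no room for a spray built by Runge approximation, as this would
create uncontrolled critical points. The new observation is that the factor
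\eqref{eq:multiplier} is itself a dominating spray as soon as $k\ge4g-1$, whatever the exponents
and the surface. We integrate locally and glue. The period obstruction then appears as a change
of complex structure, and a chart of Teichm\"uller space takes the place of the period map.

The other ingredients have a longer history. Grafting a rational function at a point is an
analytic form of smoothing an admissible covering~\cite{HM}, and is used in a similar way
in~\cite{AP}. Attaching rational pieces in order to remove obstructions is the principle behind
the comb smoothing of Koll\'ar, Miyaoka, and Mori~\cite{KMM}. The search for exact squares of
spinors in Lemma~\ref{lem:seed} follows~\cite{AP}, and the variational formulas in
Section~\ref{sec:prelim} are of classical Schiffer type.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes the terminology and describes two elementary deformations.
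The main technical result, Proposition~\ref{prop:cluster}, is proved in
Section~\ref{sec:cluster}; it creates a dominating set of ramification points with arbitrary
multiplicities. In Section~\ref{sec:graft} we use such sets to graft rational functions and to
separate critical values. Section~\ref{sec:onepole} treats functions with a single pole.
Theorems~\ref{th:triple} and~\ref{th:main} are deduced in Section~\ref{sec:proofs}, and
Theorem~\ref{th:Runge} in Section~\ref{sec:Runge}.

\section{Notation and preliminaries}\label{sec:prelim}

Let $\N=\{1,2,\ldots\}$. Throughout, $X$ is a connected compact Riemann surface of genus
$g\ge1$, meromorphic functions called $f$ or $f_\nu$ are nonconstant, and convergence of maps to
$\CP^1$ refers to the spherical metric. The set of ramification points of $f$ is $\Ram(f)$. We
denote by $Q$ the space of holomorphic quadratic differentials on $X$. A nonzero element of $Q$
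has $4g-4$ zeros, counted with multiplicity.

For $p\in\Ram(f)$ and a local coordinate $w$ at $f(p)$, define $R_p\in Q^*$ by
\[
 R_p(q)=\Res_p\frac{q}{d(w\circ f)},\qquad q\in Q.
\]
If $p$ has multiplicity $m$, the $1$-form on the right has a pole of order at most $m$, and a
change of $w$ multiplies it by $c+O(z^{m+1})$ with $c\ne0$. So $R_p$ is well defined up to a
nonzero factor. When $f(p)\neq\infty$ we use the standard coordinate.

\begin{definition}\label{def:dom}
A set $P\subset\Ram(f)$ is \emph{dominating} if the functionals $R_p$, $p\in P$, span $Q^*$. It
is \emph{$j$-dominating} if it remains dominating after the removal of any $j$ points.
\end{definition}

These properties are unchanged if $f$ is composed with a M\"obius transformation. So is
$\vartheta(f)$, when it is defined, since $d(1/f)=-df/f^2$.

\begin{definition}\label{def:conv}
Let $Y\subset X$ be finite. A sequence of meromorphic functions $f_\nu$ \emph{converges to $f$
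modulo $Y$} if $f_\nu\to f$ locally uniformly on $X\setminus Y$ and, for each
$p\in\Ram(f)\setminus Y$, the function $f_\nu$ has a ramification point $p_\nu\to p$ of the same
multiplicity as $p$. We call $p_\nu$ \emph{inherited} and usually denote it by $p$ again. The
other ramification points of $f_\nu$ are \emph{new}.
\end{definition}

\begin{lemma}\label{lem:stable}
Let $f_\nu$ converge to $f$ modulo $Y$. Then the following hold for large $\nu$.
\begin{enumerate}[\rm (i)]
\item A subset of $\Ram(f)\setminus Y$ which is dominating, or $j$-dominating, for $f$ has the
same property for $f_\nu$.
\item If $f$ and $f_\nu$ have only odd local degrees, then $\vartheta(f_\nu)\cong\vartheta(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hurwitz's theorem, $p_\nu$ is the only ramification point of $f_\nu$ in a fixed small disc
around $p$. Integrating over its boundary gives $R_{p_\nu}\to R_p$, which proves~(i).
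For~(ii), choose loops generating $H_1(X,\Z)$ which avoid $Y$ and the zeros and poles of $df$.
The function $df_\nu/df$ has an even divisor and tends to $1$ on these loops. Hence it is the
square of a meromorphic function on $X$ for large $\nu$.
\end{proof}

We shall rely on two known theorems. The first collects standard facts on the projection from
Beltrami differentials to Teichm\"uller space, written in a chart centred at $X$; see~\cite{AB}
and~\cite[Chapters 4 and 6]{Hubbard}. If $\mu=\mu(z)\,d\bar z/dz$ and $q=u(z)\,dz^2$, we let
$\mu q=\mu(z)u(z)\,d\bar z\wedge dz$.

\begin{theorem}[Ahlfors and Bers]\label{th:AB}
There is a holomorphic map $\Pscr$ from a neighbourhood of $0$ in the Banach space of bounded
Beltrami differentials on $X$ to $Q^*$ such that
\[
 \Pscr(0)=0,\qquad d\Pscr_0(\mu)(q)=\int_X\mu q,
\]
and the following holds. If $\Pscr(\mu)=0$, then $\mu$ is the Beltrami coefficient of a
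quasiconformal homeomorphism $\chi_\mu:X\to X$. These maps can be chosen to converge uniformly
to the identity as $\|\mu\|_\infty\to0$, and $\chi_\mu$ is a diffeomorphism if $\mu$ is smooth.
\end{theorem}

\begin{theorem}[Song and Xu~\cite{SX}]\label{th:SX}
Let $\alpha$ and $\beta$ be partitions of $d$, possibly equal to $(1,\ldots,1)$, and let
$\delta$ be the greatest common divisor of their parts. Let $m_1,\ldots,m_s\in\N$, $s\ge1$, have
sum $\ell(\alpha)+\ell(\beta)-2$. There is a rational function of degree $d$ with partition
$\alpha$ over $0$, partition $\beta$ over $\infty$, partitions $(m_i+1,1,\ldots,1)$ over $s$
further points, and no other ramification, if and only if $\max_i m_i<d/\delta$.
\end{theorem}

Call a smooth map $F:X\to\CP^1$ \emph{patched} if it is an orientation preserving local
diffeomorphism at each point of finitely many closed annuli, and is holomorphic and nowhere
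locally constant outside them. Its Beltrami coefficient $\mu_F=\bar\partial F/\partial F$ is
smooth and supported in the annuli. If $\Pscr(\mu_F)=0$, then $F\circ\chi_{\mu_F}^{-1}$ is a
meromorphic function on $X$, the \emph{straightening} of $F$. It has the same local degrees and
critical values as $F$. We obtain patched maps from a meromorphic function $f$ in two ways.

\subsection{Shifting critical values}\label{ss:shift}
Let $P\subset\Ram(f)$ be a set on which $f$ is finite. Choose disjoint small discs around the
points $p\in P$, containing no poles and no other ramification points. Let $\rho_p$ be a smooth
radial function with compact support in the disc around $p$ and equal to $1$ near $p$. For small
$t\in\C^P$ the map
\[
 f^t=f+\sum_{p\in P}t_p\rho_p
\]
is patched. It has the same ramification points and multiplicities as $f$, and its value at
$p\in P$ is $f(p)+t_p$. Its Beltrami coefficient
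$\mu^t=\sum_p t_p\bar\partial\rho_p/(\partial f+t_p\partial\rho_p)$ is holomorphic in $t$, and
Stokes' theorem gives
\begin{equation}\label{eq:shift}
 \frac{\partial}{\partial t_p}\Big|_{t=0}\Pscr(\mu^t)(q)
 =\int_X\bar\partial\rho_p\wedge\frac{q}{df}=-2\pi i\,R_p(q).
\end{equation}
So $P$ is dominating precisely when $t\mapsto\Pscr(\mu^t)$ is a submersion at $0$.

\subsection{Replacing the function on a disc}\label{ss:replace}
Let $x\in X$ and $n=\ord_xf\ne0$. After multiplying $f$ by a nonzero constant, there is a
coordinate disc $\{|z|<3\}$ centred at $x$ on which $f=z^n$. Let $\Hscr$ be the Banach space of
bounded holomorphic functions on $\Omega=\{1/2<|z|<3\}$. Fix a smooth function $\rho$ with
$\rho=1$ on $\{|z|\le1\}$ and $\rho=0$ on $\{|z|\ge2\}$. Suppose that $h$ is meromorphic on
$\{|z|<3\}$ and $h=(z+v)^n$ on $\Omega$, where $v\in\Hscr$ is small. Then
\begin{equation}\label{eq:Fh}
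 F_h=\begin{cases}
 h&\text{on }\{|z|\le1\},\\
 (z+\rho v)^n&\text{on }\{1\le|z|\le2\},\\
 f&\text{elsewhere}
 \end{cases}
\end{equation}
is a patched map. Its Beltrami coefficient is supported in $\{1\le|z|\le2\}$, where it equals
$\mu(v)=v\rho_{\bar z}/(1+(\rho v)_z)$. Hence $T(v)=\Pscr(\mu(v))$ is holomorphic near
$0\in\Hscr$, and $T(0)=0$. If $q=u(z)\,dz^2$ on the disc, then by Stokes' theorem
\begin{equation}\label{eq:dT}
 dT_0(v)(q)=-\oint_{|z|=1}v(z)u(z)\,dz.
\end{equation}

\section{Dominating sets with arbitrary multiplicities}\label{sec:cluster}

In this section we show that a dominating set can be created at a pole, or split off from a zero
of high order, without changing the complex structure of $X$. Nothing is assumed about the other
ramification points of the function.

\begin{proposition}\label{prop:cluster}
Let $f$ be a meromorphic function on $X$, let $x\in X$, and put $n=\ord_xf$. Let
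$m_1,\ldots,m_k\in\N$ with $k\ge4g-1$, put $M=m_1+\cdots+m_k$, and assume that $n<0$ or $n>M$.
Then there are meromorphic functions $f_\nu$ converging to $f$ modulo $\{x\}$ with the following
properties.
\begin{enumerate}[\rm (i)]
\item $f_\nu$ has $k$ new ramification points of multiplicities $m_1,\ldots,m_k$. They are not
poles, and they form a dominating set.
\item There is a point $x_\nu\to x$ with $\ord_{x_\nu}f_\nu=n-M$, and apart from $x_\nu$ there
are no further new ramification points.
\item The inherited points keep their critical values. If $x$ is the only pole of $f$, then
$x_\nu$ is the only pole of $f_\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{ss:replace} and set $J=k-1\ge4g-2$. The proof has four steps.

\smallskip
\noindent\emph{Step 1: The spray.}
For $a\in\C^k$ write
\[
 \prod_{l=1}^k\Big(1-\frac{a_l}{z}\Big)^{m_l}=\sum_{j=0}^Mb_j(a)z^{-j}
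 =\exp\Big(-\sum_{j\ge1}\frac{\pi_j(a)}{j}z^{-j}\Big),
 \qquad \pi_j(a)=\sum_{l=1}^km_la_l^j,
\]
where the last series converges for large $|z|$. Since $n\notin\{0,\ldots,M\}$, we may define
\[
 h_a(z)=\sum_{j=0}^M\frac{n}{n-j}\,b_j(a)\,z^{n-j}.
\]
Then
\begin{equation}\label{eq:ha}
 h_a'(z)=nz^{n-1-M}\prod_{l=1}^k(z-a_l)^{m_l},\qquad
 h_{\varepsilon a}(\varepsilon z)=\varepsilon^nh_a(z).
\end{equation}
If the $a_l$ are distinct and nonzero, then $\ord_0h_a=n-M$, and the ramification points of $h_a$
in $\C\setminus\{0\}$ are the $a_l$, with multiplicities $m_l$.

For small $a$ we have $h_a=(z+v_a)^n$ on $\Omega$, where
\[
 v_a=z\big((h_a/z^n)^{1/n}-1\big)=\sum_{j\ge1}t_j(a)z^{1-j}\in\Hscr
\]
depends holomorphically on $a$, and $t_j$ is a homogeneous polynomial of degree $j$. Comparing
coefficients gives
\begin{equation}\label{eq:tj}
 t_j=-\frac{\pi_j}{j(n-j)}+\big(\text{terms of degree at least $2$ in }
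 \pi_1,\ldots,\pi_{j-1}\big),\qquad 1\le j\le J.
\end{equation}

\smallskip
\noindent\emph{Step 2: The centre of the spray.}
The $J$ homogeneous equations $\pi_1=\cdots=\pi_J=0$ in $J+1$ unknowns have a solution $a^0\ne0$.
We claim that its coordinates are distinct and nonzero. Let $c_1,\ldots,c_s$ be the distinct
nonzero values among them. Then $\sum_{i=1}^sM_ic_i^j=0$ for $j=1,\ldots,J$, where each $M_i$ is
a nonempty sum of numbers $m_l$ and hence positive. If $s\le J$, this contradicts the
nonvanishing of the Vandermonde determinant. So $s=k$, as claimed.

The differentials $d\pi_j=j\sum_lm_la_l^{j-1}da_l$, $1\le j\le J$, are independent at $a^0$,
again by Vandermonde. By~\eqref{eq:tj}, the map $(t_1,\ldots,t_J):\C^k\to\C^J$ vanishes at $a^0$
and is a submersion there. Choose a holomorphic local section $\tau\mapsto a(\tau)$ of it with
$a(0)=a^0$.

\smallskip
\noindent\emph{Step 3: Restoring the complex structure.}
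For $(\varepsilon,\sigma)\in\C\times\C^J$ near the origin, set
\[
 a[\varepsilon,\sigma]
 =a\big(\varepsilon^{J-1}\sigma_1,\varepsilon^{J-2}\sigma_2,\ldots,\sigma_J\big).
\]
By the homogeneity of the $t_j$,
\[
 v_{\varepsilon a[\varepsilon,\sigma]}
 =\varepsilon^J\Big(\sum_{j=1}^J\sigma_jz^{1-j}+O(\varepsilon)\Big)\quad\text{in }\Hscr,
\]
uniformly in $\sigma$. Hence
$\Theta(\varepsilon,\sigma)=\varepsilon^{-J}T(v_{\varepsilon a[\varepsilon,\sigma]})$ extends
holomorphically to $\varepsilon=0$. If $q=\sum_{j\ge0}u_jz^j\,dz^2$ near $x$, then
by~\eqref{eq:dT}
\[
 \Theta(0,\sigma)(q)=-2\pi i\sum_{j=2}^J\sigma_ju_{j-2}.
\]
A nonzero $q$ vanishes at $x$ to order at most $4g-4\le J-2$. Therefore the linear map
$\Theta(0,\cdot):\C^J\to Q^*$ is onto. The implicit function theorem gives a holomorphic map
$\sigma(\varepsilon)$ with $\sigma(0)=0$ and $\Theta(\varepsilon,\sigma(\varepsilon))=0$.

Choose positive numbers $\varepsilon_\nu\to0$, and put
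$a^\nu=a[\varepsilon_\nu,\sigma(\varepsilon_\nu)]$, so that $a^\nu\to a^0$. Let $F_\nu$ be the
patched map~\eqref{eq:Fh} with $h=h_{\varepsilon_\nu a^\nu}$. We have $\Pscr(\mu_{F_\nu})=0$ and
$\mu_{F_\nu}\to0$. So $F_\nu$ has a straightening $f_\nu=F_\nu\circ\chi_\nu^{-1}$, where
$\chi_\nu$ tends to the identity and is holomorphic on $\{|z|<1\}$. Since $F_\nu\to f$ locally
uniformly off $x$, the functions $f_\nu$ converge to $f$ modulo $\{x\}$. With $x_\nu=\chi_\nu(x)$,
all assertions now follow from Step~1, except that the points
$\chi_\nu(\varepsilon_\nu a^\nu_l)$ form a dominating set.

\smallskip
\noindent\emph{Step 4: Domination.}
We first consider the rescaled limit.

\begin{claim}\label{cl:poly}
Let $u$ be a polynomial of degree at most $k-3$. If $\eta=u(\zeta)\,d\zeta/h_{a^0}'(\zeta)$ has
zero residue at each of $a^0_1,\ldots,a^0_k$, then $u=0$.
\end{claim}

\begin{proof}
By~\eqref{eq:ha}, $\eta$ has a pole of order at most $m_l$ at $a_l^0$, it has order at least
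$M+1-n$ at $0$, and $\eta/d\zeta=O(\zeta^{k-2-n})$ at infinity. If $n<0$, then $\eta$ is
holomorphic at $0$. If $n>M\ge k$, then it is holomorphic at $\infty$. In either case all
residues of $\eta$ vanish, so $\eta=d\psi$ for a rational function $\psi$. The poles of $\psi$ at
the points $a_l^0$ have total order at most $M-k$.

If $n<0$, normalize $\psi(0)=0$. This zero has order at least $M+2-n$. The pole at $\infty$ has
order at most $k-1-n$, so $\psi$ has at most $M-1-n$ poles in all.

If $n>M$, normalize $\psi(\infty)=0$. This zero has order at least $n-k+1$. The pole at $0$ has
order at most $n-1-M$, so $\psi$ has at most $n-k-1$ poles in all.

In both cases $\psi$ would have more zeros than poles unless it vanishes identically. So $u=0$.
\end{proof}

Suppose that domination fails for infinitely many $\nu$. After passing to a subsequence, there
are $q_\nu\to q\ne0$ in $Q$ such that $q_\nu/df_\nu$ has zero residue at all $k$ points. On
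$\{|z|<1\}$ write
\[
 \chi_\nu^*q_\nu=U_\nu(z)\,dz^2,\qquad U_\nu(z)=\sum_{j\ge0}u_{\nu,j}z^j.
\]
These differentials converge locally uniformly to $q$, which vanishes at $x$ to order at most
$4g-4\le k-3$. Hence there is $c>0$ such that
\[
 \kappa_\nu:=\max_{j\le k-3}|u_{\nu,j}|\,\varepsilon_\nu^j\ge c\,\varepsilon_\nu^{k-3}
\]
for large $\nu$. By the Cauchy estimates, the terms with $j\ge k-2$ contribute
$O(\varepsilon_\nu^{k-2})$ to $U_\nu(\varepsilon_\nu\zeta)$ on each compact subset of $\C$. So a
subsequence of $U_\nu(\varepsilon_\nu\zeta)/\kappa_\nu$ converges locally uniformly on $\C$ to a
nonzero polynomial $u$ of degree at most $k-3$. By the scaling law in~\eqref{eq:ha}, the form
$U_\nu(\varepsilon_\nu\zeta)\,d\zeta/h'_{a^\nu}(\zeta)$ has zero residue at each $a_l^\nu$.
Integrating over small fixed circles around the $a^0_l$ and passing to the limit contradicts
Claim~\ref{cl:poly}. Discarding finitely many $\nu$ completes the proof.
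\end{proof}

\section{Grafting rational functions and separating critical values}\label{sec:graft}

Once a dominating set is available, any small change of complex structure can be undone by
shifting its critical values. We use this in two ways. The first replaces a point by the
ramification points of a rational function.

\begin{proposition}\label{prop:graft}
Let $f$ be a meromorphic function on $X$ with a zero of order $n\ge1$ at $x$, and let
$A\subset\Ram(f)\setminus\{x\}$ be a dominating set on which $f$ is finite. Let $H$ be a rational
function with $H(\zeta)=\zeta^n(1+O(1/\zeta))$ at infinity. Then there are meromorphic functions
$f_\nu$ converging to $f$ modulo $\{x\}$, and constants $\lambda_\nu\ne0$, such that the
following hold.
\begin{enumerate}[\rm (i)]
\item The new ramification points of $f_\nu$ correspond bijectively to the ramification points
$c\in\C$ of $H$. The point corresponding to $c$ has the same multiplicity as $c$, and its
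critical value is $\lambda_\nu H(c)$.
\item If $H$ is a polynomial, then the poles of $f_\nu$ have the same number and orders as those
of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $f$ as in Section~\ref{ss:replace}; the constant factor is absorbed in $\lambda_\nu$.
For small $\varepsilon>0$, the function $h^\varepsilon(z)=\varepsilon^nH(z/\varepsilon)$ equals
$(z+v^\varepsilon)^n$ on $\Omega$, where $v^\varepsilon\to0$ in $\Hscr$ as $\varepsilon\to0$. All
its ramification points in $\C$ lie in $\{|z|<1/2\}$. Choose the functions $\rho_p$, $p\in A$, of
Section~\ref{ss:shift} with supports disjoint from $\{|z|\le2\}$. The patched map
\[
 F_{\varepsilon,t}=F_{h^\varepsilon}+\sum_{p\in A}t_p\rho_p
\]
has Beltrami coefficient $\mu(v^\varepsilon)+\mu^t$. The holomorphic map
$(v,t)\mapsto\Pscr(\mu(v)+\mu^t)$ vanishes at $(0,0)\in\Hscr\times\C^A$, and its partial
differential in $t$ is onto there by~\eqref{eq:shift}. The implicit function theorem gives
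$t(\varepsilon)\to0$ with $\Pscr(\mu(v^\varepsilon)+\mu^{t(\varepsilon)})=0$. The straightenings
of $F_{\varepsilon,t(\varepsilon)}$ along a sequence $\varepsilon\to0$ have the stated properties.
\end{proof}

The second application is a general position result.

\begin{proposition}\label{prop:separate}
Let $f$ be a meromorphic function on $X$, let $P\subset\Ram(f)$ be $2$-dominating, and let
$W\subset\CP^1$ be finite. Then there are meromorphic functions $f_\nu$ converging to $f$ modulo
$\varnothing$, without new ramification points, such that the critical values of $f_\nu$ at the
points of $P$ are pairwise distinct and lie outside $W$, and the other critical values are
unchanged.
\end{proposition}

\begin{proof}
After a M\"obius transformation, $f$ is finite on $P$. By~\eqref{eq:shift}, the set
$Z=\{t\in\C^P:\Pscr(\mu^t)=0\}$ is a complex submanifold near $0$, with tangent space
$\{t:\sum_pt_pR_p=0\}$ at $0$. If $p\ne p'$ lie in $P$, then $P\setminus\{p,p'\}$ is dominating,
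so $t\mapsto(t_p,t_{p'})$ maps this tangent space onto $\C^2$. Hence none of the finitely many
functions
\[
 f(p)+t_p-f(p')-t_{p'},\qquad f(p)+t_p-w\quad(w\in W\cap\C)
\]
vanishes identically near $0$ in $Z$. Choose points $t\to0$ in $Z$ outside their zero sets, and
straighten the maps $f^t$.
\end{proof}

\section{Functions with a single pole}\label{sec:onepole}

The critical points of a polynomial can be given arbitrary multiplicities. In this section we
prove the corresponding statement in positive genus, together with the domination property needed
later.

\begin{theorem}\label{th:onepole}
Let $m_1,\ldots,m_r\in\N$ with $r\ge7g-1$. There is a meromorphic function $f$ on $X$ with a
single pole, of order $m_1+\cdots+m_r-2g+1$, whose other ramification points are $r$ distinct
points of multiplicities $m_1,\ldots,m_r$ and form a $1$-dominating set. If all $m_i$ equal $2$,
then $\vartheta(f)$ can be prescribed.
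\end{theorem}

We start from a solution in which the points are allowed to collide, with each other and with the
pole.

\begin{lemma}\label{lem:seed}
Let $x\in X$ and $m_1,\ldots,m_{3g}\in\N$, and put $D=m_1+\cdots+m_{3g}-2g+2$. There are points
$p_1,\ldots,p_{3g}\in X$, not necessarily distinct or different from $x$, and a meromorphic
function $f$ on $X$ such that
\[
 (df)=m_1p_1+\cdots+m_{3g}p_{3g}-Dx.
\]
If all $m_i$ equal $2$, then $\vartheta(f)$ can be prescribed.
\end{lemma}

\begin{proof}
Let $V=H^0(X,K_X(Dx))$, where $K_X$ is the canonical bundle. Forms in $V$ have no residue at $x$,
so the exact ones make up a linear subspace $V_0$ of codimension at most $2g$.

Consider the map from $X^{3g}$ to the Picard variety of degree $\sum m_i$ which sends $(p_i)$ to
the class of $\sum m_ip_i$. Its codifferential takes a holomorphic $1$-form $\phi$ to
$(m_i\phi(p_i))_i$. This is injective when the $p_i$ are distinct, since $3g>2g-2$. The image of
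the map is thus a closed analytic set with interior points, so the map is onto. Its fibre $Y$ over
$K_X(Dx)$ is a nonempty projective variety of dimension at least $2g$. The natural map from $Y$ to
the complete linear system $\CP(V)$ has finite fibres, so its image has dimension at least $2g$
and meets $\CP(V_0)$. A point of the intersection gives the required form $df$.

If all $m_i$ equal $2$ and $L$ is a theta characteristic, we argue directly. The space
$H^0(X,L((2g+1)x))$ has dimension $2g+1$. The $2g$ periods of $s^2$ are quadratic forms on it, so
they have a common zero $s\ne0$. Then $s^2=df$, the divisor of $s$ has the form
$p_1+\cdots+p_{3g}-(2g+1)x$, and $\vartheta(f)\cong L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:onepole}]
Let $f_1$ be given by Lemma~\ref{lem:seed} for $m_1,\ldots,m_{3g}$, and set
$I=\{i\le3g:p_i\ne x\}$. Since $f_1$ is nonconstant, $x$ is a pole of $f_1$, and it is the only
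one. Apply Proposition~\ref{prop:cluster} at $x$ with the multiplicities $m_i$,
$i\in\{1,\ldots,r\}\setminus I$. There are at least $r-3g\ge4g-1$ of them. We obtain a function
$f_2$ with a single pole and a dominating set $A$ of ramification points having these
multiplicities.

Each remaining ramification point $y$ of $f_2$, other than the pole, has multiplicity
$n-1=\sum_{i\in I_y}m_i$, where the sets $I_y$ form a partition of $I$. Choose distinct numbers
$c_i\in\C$, $i\in I_y$, and a polynomial $H$ with $H'=n\prod_{i\in I_y}(\zeta-c_i)^{m_i}$.
Proposition~\ref{prop:graft}, applied to $f_2-f_2(y)$, replaces $y$ by distinct points of
multiplicities $m_i$, $i\in I_y$. The pole remains unique, and $A$ remains dominating by
Lemma~\ref{lem:stable}. Treating the points $y$ one after another, we arrive at a function $f$
with a single pole whose other ramification points form a set $P\supset A$ with the required
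multiplicities. The order of the pole follows from $\deg(df)=2g-2$.

For $q\in Q$, the form $q/df$ is holomorphic outside $P$, so $\sum_{p\in P}R_p=0$ by the residue
theorem. Thus each $R_p$ lies in the span of the others. Since $P$ is dominating, it is
$1$-dominating.

If all $m_i$ equal $2$, then every function in the construction has only odd local degrees, and
Lemma~\ref{lem:stable} gives $\vartheta(f)\cong\vartheta(f_1)$.
\end{proof}

\section{Completion of the proofs of Theorems~\ref{th:triple} and~\ref{th:main}}
\label{sec:proofs}

In both proofs we add a second dominating set, graft a rational function at the remaining point of
high multiplicity, and separate the critical values. Each function is taken so far along the
relevant sequence that Lemma~\ref{lem:stable} applies. We use the following observation.
\begin{enumerate}[$(*)$]
\item If $P_1$ is $1$-dominating and $B$ is a dominating set disjoint from $P_1$, then every set of
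ramification points containing $P_1\cup B$ is $2$-dominating.
\end{enumerate}
Indeed, removing two points either leaves $B$ intact or removes at most one point of $P_1$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
After M\"obius transformations of the source and the target of $H$, we may assume that
$w_0=\infty$ and $H(\zeta)=\zeta^N(1+O(1/\zeta))$ at infinity. All other poles of $H$ are simple.

Apply Theorem~\ref{th:onepole} to the first $r-(4g-1)\ge7g-1$ multiplicities, and call the
resulting $1$-dominating set $P_1$. Then apply Proposition~\ref{prop:cluster} at the pole with the
last $4g-1$ multiplicities, and call the new dominating set $B$. We obtain a function $f_1$ with a
single pole $x$, of order $N$. Its other ramification points form the set $P=P_1\cup B$ and have
multiplicities $m_1,\ldots,m_r$. By~$(*)$, $P$ is $2$-dominating.

Choose $b\in\C\setminus f_1(P)$. The function $1/(f_1-b)$ has a zero of order $N$ at $x$ and is
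finite on $P$. Apply Proposition~\ref{prop:graft} to it, with the set $P$ and the function $H$,
and divide by $\lambda_\nu$. The ramification points of the resulting function $f_2$ are the
points of $P$ and one point for each ramification point $c\in\C$ of $H$, with the same
multiplicity and critical value as $c$. The multiplicities add up to
\[
 \sum_{i=1}^rm_i+(2d-2)-(N-1)=2d+2g-2,
\]
so $f_2$ has degree $d$. Finally, apply Proposition~\ref{prop:separate} to $f_2$ and $P$, taking
for $W$ the set of critical values of $H$, which contains $w_0$. Let $f$ be the result, and let
$w_1,\ldots,w_r$ be its values on $P$. A partition of $d$ is determined by its parts greater than
$1$, so (i)--(iii) hold.
\end{proof}

Theorem~\ref{th:main} already yields triple ramification on every surface. To reach the degree
stated in Theorem~\ref{th:triple}, we split the second dominating set off from the pole instead of
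adding it.

\begin{proof}[Proof of Theorem~\ref{th:triple}]
Theorem~\ref{th:onepole}, with $r=7g-1$ and all $m_i=2$, gives a function $f_1$ with
$\vartheta(f_1)\cong L$ and a single pole $x$, of order $12g-1$. Its other ramification points
form a $1$-dominating set $P_1$ of $7g-1$ triple points. Choose $b\in\C\setminus f_1(P_1)$, and
apply Proposition~\ref{prop:cluster} to $1/(f_1-b)$ at $x$, with $k=4g-1$ and all $m_l=2$. This is
allowed because $n=12g-1>8g-2=M$. We obtain a function $f_2$ whose ramification points are those
of $P_1$, a dominating set $B$ of $4g-1$ triple points, and a zero of order $4g+1$. The function
$f_2$ is finite on $P_1\cup B$.

Put $d'=d-8g+2\ge4g+1$. By Theorem~\ref{th:SX} with $\alpha=\beta=(1,\ldots,1)$, there is a
rational function $H$ of degree $d'$ whose ramification points are one point of multiplicity $4g$
and $d'-2g-1$ triple points. Normalize it so that $H(\zeta)=\zeta^{4g+1}(1+O(1/\zeta))$ at
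infinity, and graft it at the zero of order $4g+1$ by Proposition~\ref{prop:graft}. The resulting
function has only triple ramification points, and their number is
\[
 (7g-1)+(4g-1)+(d'-2g-1)=d+g-1.
\]
Hence its degree is $d$. By~$(*)$ and Proposition~\ref{prop:separate}, we may make all critical
values distinct, which gives~(i). All local degrees have been odd at every stage, so~(ii) follows
from Lemma~\ref{lem:stable}.
\end{proof}

\section{Approximation and the proof of Theorem~\ref{th:Runge}}\label{sec:Runge}

We first prove a Mittag-Leffler theorem for functions with odd local degrees. Here the scheme
of~\cite[Section~3]{AV} applies with ordinary periods.

\begin{proposition}\label{prop:ML}
Let $K$ be as in Theorem~\ref{th:Runge}, and let $f$ be a locally injective meromorphic function
on a neighbourhood of $K$. Then there are meromorphic functions $f_\nu$ on $X$, with only odd
local degrees, such that $f_\nu-f$ is holomorphic and tends uniformly to $0$ on a fixed
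neighbourhood of $K$.
\end{proposition}

We use the theorem of Mergelyan and Bishop in the following form (see~\cite{FFW,Royden}). If
$C\subset X$ is compact, $X\setminus C$ is connected, and $x\notin C$, then every function which
is continuous on $C$ and holomorphic in its interior is a uniform limit on $C$ of meromorphic
functions on $X$ with no pole other than $x$.

\begin{proof}
Fix $x\notin K$. Replace $K$ by a smoothly bounded compact neighbourhood which omits $x$, has
connected complement, lies in the domain of $f$, and has no poles of $f$ on its boundary. Let
$E\subset K$ be the set of poles of $f$ in $K$; they are simple. Attach finitely many disjoint
smooth arcs to $K$ to obtain a connected compact set $S$ whose complement $\Delta$ is an open disc
containing $x$. Extend $f$ smoothly to $S$ so that it immerses each arc into $\C$. Then $df$ is a
section of $K_X$ over $S$ with double poles on $E$ and no zeros. The obstruction to taking its
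square root in a given theta characteristic lies in $H^1(S,\Z/2)=H^1(X,\Z/2)$. So $df=s^2$ for a
section $s$ over $S$ of a suitable theta characteristic $L$.

Sums of sufficiently many points of $\Delta$ cover the Jacobian. Hence every line bundle on $X$
has a meromorphic section with no pole other than $x$ and with all its zeros in $\Delta$. Applying
this to $\mathcal O(-E)$ and $L(-E)$, we find a meromorphic function $\varphi$ and a meromorphic
section $\sigma$ of $L$ which are holomorphic off $x$ and whose zeros on $S$ are precisely simple
zeros at the points of $E$. Since $H^1(X,L(jx-E))=0$ for large $j$, there is also a meromorphic
section $s_0$ of $L$, holomorphic off $E\cup\{x\}$, such that $s-s_0$ is holomorphic and vanishes
at the points of $E$. Then $u=(s-s_0)/\sigma$ is continuous on $S$ and holomorphic in its
interior. Approximate $u$ on $S$ by meromorphic functions $u_\nu$ with no pole other than $x$,
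and put $s_\nu=s_0+\sigma u_\nu$. The forms $s_\nu^2-df=(u_\nu-u)\,\sigma(s_\nu+s)$ have no poles
on $S$ and tend uniformly to $0$ there.

Choose a connected piecewise smooth graph $\Gamma\subset S\setminus E$ such that
$H_1(\Gamma,\Z)\to H_1(X,\Z)$ is an isomorphism; its complement in $X$ is connected. A spanning
tree determines a basis of loops $\gamma_1,\ldots,\gamma_{2g}$, each of which contains an edge not
used by the others. By approximating on $\Gamma$ continuous functions supported in these edges, we
find meromorphic functions $\psi_1,\ldots,\psi_{2g}$ with no pole other than $x$ such that the
matrix $\big(\int_{\gamma_i}\varphi^2\psi_j\,df\big)_{i,j}$ is invertible. Consider the sprays and
period maps
\[
 \omega_\nu(t)=s_\nu^2\Big(1+\varphi^2\sum_{j=1}^{2g}t_j\psi_j\Big)^2,\qquad
 \Qscr_\nu(t)=\Big(\int_{\gamma_i}\omega_\nu(t)\Big)_{i=1}^{2g},\qquad t\in\C^{2g}.
\]
The maps $\Qscr_\nu$ converge locally uniformly to the analogous map with $s$ in place of $s_\nu$.
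That map vanishes at $0$ and has invertible differential there. So there are $t^\nu\to0$ with
$\Qscr_\nu(t^\nu)=0$.

The factor $\varphi^2$ cancels the poles of $s_\nu^2$ on $E$. Hence $\omega_\nu(t^\nu)-df$ has no
poles on $S$ and tends uniformly to $0$ there. It follows that $\omega_\nu(t^\nu)$ has no residues
on $E$, and so none at $x$. It is therefore exact, and its divisor is even. Its primitive $f_\nu$
which agrees with $f$ at a fixed point of $S\setminus E$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Runge}]
By Proposition~\ref{prop:ML} and Hurwitz's theorem, we may assume that the given function $f$ is
meromorphic on $X$, has only odd local degrees, and has no ramification points in $K$. Pick a
point outside $K$ and make it a pole by a M\"obius transformation, to be undone afterwards. Apply
Proposition~\ref{prop:cluster} there with $k=4g-1$ and all $m_l=e-1$. This changes $f$ arbitrarily
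little on $K$ and creates a dominating set $A$ of points of local degree $e$. All ramification
points still lie outside $K$. If $e$ is odd, then all local degrees are still odd.

Let $y\notin A$ be a ramification point of local degree $n\ne e$. By the last remark, there is an
arbitrarily large $j\in\N$ for which $n-1+j(e-1)$ is even, say equal to $2d'-2$. Take $j$ so large
that $d'\ge\max\{n,e\}$. Theorem~\ref{th:SX} gives a rational function whose ramification points
are one point of local degree $n$ and $j$ points of local degree $e$. After M\"obius
normalizations, Proposition~\ref{prop:graft} replaces $y$ by $j$ points of local degree $e$. The
change on $K$ is as small as we wish, the inherited points stay outside $K$, and $A$ remains
dominating. Repeating this for each of the finitely many such points $y$ proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
L.~Ahlfors and L.~Bers,
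{\em Riemann's mapping theorem for variable metrics},
Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem{AF}
A.~Alarc\'on and F.~Forstneri\v c,
{\em Null curves and directed immersions of open Riemann surfaces},
Invent. Math. \textbf{196} (2014), 733--771.

\bibitem{AV}
A.~Alarc\'on and T.~Vrhovnik,
{\em The Mittag-Leffler theorem for proper minimal surfaces and directed meromorphic curves},
arXiv:2411.16268.

\bibitem{AP}
M.~Artebani and G.~P.~Pirola,
{\em Algebraic functions with even monodromy},
Proc. Amer. Math. Soc. \textbf{133} (2005), 331--341.

\bibitem{EKS}
A.~L.~Edmonds, R.~S.~Kulkarni, and R.~E.~Stong,
{\em Realizability of branched coverings of surfaces},
Trans. Amer. Math. Soc. \textbf{282} (1984), 773--790.

\bibitem{FMNP}
G.~Farkas, R.~Moschetti, J.~C.~Naranjo, and G.~P.~Pirola,
{\em Alternating Catalan numbers and covers with triple ramification},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 665--690.

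\bibitem{FFW}
J.~E.~Forn\ae ss, F.~Forstneri\v c, and E.~F.~Wold,
{\em Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan},
In: ``Advancements in complex analysis'', Springer, Cham, 2020, 133--192.

\bibitem{Fried}
M.~D.~Fried,
{\em Alternating groups and moduli space lifting invariants},
Israel J. Math. \textbf{179} (2010), 57--125.

\bibitem{FKK}
M.~Fried, E.~Klassen, and Y.~Kopeliovich,
{\em Realizing alternating groups as monodromy groups of genus one covers},
Proc. Amer. Math. Soc. \textbf{129} (2001), 111--119.

\bibitem{HM}
J.~Harris and D.~Mumford,
{\em On the Kodaira dimension of the moduli space of curves},
Invent. Math. \textbf{67} (1982), 23--86.

\bibitem{Hubbard}
J.~H.~Hubbard,
``Teichm\"uller theory and applications to geometry, topology, and dynamics'', Vol.~1,
Matrix Editions, Ithaca, NY, 2006.

\bibitem{KMM}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori,
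{\em Rationally connected varieties},
J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem{Lian}
C.~Lian,
{\em Enumerating pencils with moving ramification on curves},
J. Algebraic Geom. \textbf{32} (2023), 143--182.

\bibitem{MV}
K.~Magaard and H.~V\"olklein,
{\em The monodromy group of a function on a general curve},
Israel J. Math. \textbf{141} (2004), 355--368.

\bibitem{Royden}
H.~L.~Royden,
{\em Function theory on compact Riemann surfaces},
J. Analyse Math. \textbf{18} (1967), 295--327.

\bibitem{Schroer}
S.~Schr\"oer,
{\em Curves with only triple ramification},
Ann. Inst. Fourier (Grenoble) \textbf{53} (2003), 2225--2241.

\bibitem{Serre}
J.-P.~Serre,
{\em Rev\^etements \`a ramification impaire et th\^eta-caract\'eristiques},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 547--552.

\bibitem{SX}
J.~Song and B.~Xu,
{\em On rational functions with more than three branch points},
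Algebra Colloq. \textbf{27} (2020), 231--246; arXiv:1510.06291.

\end{thebibliography}

\end{document}
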